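\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ot}{\tilde{O}}

\title{Maximum-Likelihood Accuracy for Surface Codes\\ in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give nearly-linear time decoders for toric and planar surface codes that match the accuracy of maximum-likelihood decoding. The noise consists of independent bit flips, with or without measurement errors. On a lattice of side $L$ with $n$ fault locations, our first decoder always takes $\Ot(n)$ time and attains the optimal error exponent. Whenever that exponent is positive, our second decoder takes $\Ot(n)$ expected time, and its failure probability is at most $1+e^{-L/\ln L}$ times the optimum.

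Both decoders cut the lattice into thin slabs and replace each slab by a single weighted vote. The weight comes from likelihood ratios in boxes of polylogarithmic size. A switching argument bounds an exponential moment of each vote by the same quantity that limits the optimal decoder. The sum of the votes is therefore a confidence score whose undetected errors are far rarer than the errors of maximum-likelihood decoding itself.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Decoding the surface code \cite{Kit03,DKLP02} is an inference problem on a grid. A random set of edges is faulty, and we see the vertices that meet an odd number of them. We must recover the parity of the number of faulty edges that cross a fixed cut. The grid has two dimensions when measurements are perfect and three when they are noisy. The best possible rule, maximum-likelihood decoding, adds up the probabilities of all explanations with each parity and picks the larger total. Below threshold its failure probability decays exponentially in the side length. The rate of this decay determines how many physical qubits a computation needs \cite{BV13}.

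Fast decoders do not compute these sums. Minimum-weight matching finds a single most likely explanation, and is measurably less accurate \cite{WHP03}. Clustering and union-find decoders \cite{BH13,DN21} run in close to linear time and give up further accuracy. Erasure noise is an exception, since it can be decoded optimally in linear time \cite{DZ20}. Tensor network contraction \cite{BSV14}, ensembles \cite{SNV24} and cluster expansions \cite{Agi26} come close to the optimum in experiments, but have no such guarantee as the code grows.

The decoders known to be optimal are slower. With perfect measurements, Bravyi, Suchara and Vargo \cite{BSV14} decode the planar code exactly in $O(n^2)$ arithmetic operations. Bazzi \cite{Baz26} used nested dissection to reduce this to $O(n^{\omega/2})$ operations, or $\Ot(n^{1+\omega/2})$ bit operations, and gave an $O(n^3)$ algorithm for the torus.\footnote{Here $\omega$ is the matrix multiplication exponent, and $\Ot$ hides a fixed power of $\log n$.} The exponent $\omega/2$ cannot be improved for the underlying problem of counting weighted planar matchings exactly, in algebraic models \cite{CW26}. With noisy measurements, Tobias, Breuckmann and Placke \cite{TBP26} list maximum-likelihood decoding as open. They give a sampling decoder and argue non-rigorously that it takes polynomial time on typical inputs. The recent approximation scheme for counting perfect matchings \cite{Ope26,LM26} makes such sampling rigorous, at the price of a large polynomial.

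This leaves the question of whether optimal accuracy and nearly-linear time can be had together. We show that they can. Let $\opt(L)$ be the failure probability of maximum-likelihood decoding on the $d$-dimensional torus of side $L$, which has $n=dL^d$ edges. We call the noise \emph{subthreshold} if $\opt(L)\le e^{-cL}$ for some $c>0$ and infinitely many $L$.

\begin{theorem}
\label{thm:main}
Fix $d\ge2$ and rational fault rates $p_1,\dots,p_d\in(0,1/2)$, one for each direction.
\begin{enumerate}
\item There is a randomized decoder that takes $\Ot(n)$ time on every input and fails with probability at most $e^{o(L)}\opt(L)$. For subthreshold noise the factor is $e^{O(L/\log L)}$.
\item Suppose that the noise is subthreshold. For all large $L$ and any $e^{-L/\ln L}\le\epsilon\le1$, there is a randomized decoder that fails with probability at most $(1+\epsilon)\opt(L)$ and takes $\Ot(n)$ expected time. It takes $\Ot(n)$ time except with probability $e^{-\Omega(L)}$, and $\poly(n/\epsilon)$ time on every input.
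\end{enumerate}
\end{theorem}

Probabilities and expectations are over the noise and the coins of the decoder. Running times count bit operations on a random access machine. The same bounds hold for planar codes and for memory experiments with polynomially many rounds (Appendix \ref{sec:planar}). Independent $X$ and $Z$ errors are handled by decoding each type separately. To our knowledge, no nearly-linear time decoder was known to attain even the optimal exponent at a fixed positive noise rate.

Our second decoder runs the first and calls a slow decoder when the confidence is low. This two-tier design is common in practice \cite{Del20,SNV24,Tos25}, where the confidence is often the gap between the best explanations in the two classes \cite{GNBJ23}. The trade-off between abstaining and erring goes back to Forney \cite{For68}. The difficulty in using it here is that $\opt(L)$ is exponentially small, with an unknown exponent. A fast decoder must be confidently wrong less often than that, whereas a computation confined to windows of polylogarithmic size is reliable only up to a quasi-polynomially small probability.

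We get around this by splitting the lattice into slabs that share no edges. Their mistakes are exactly independent, so each slab only needs quasi-polynomial reliability. What remains is to give each slab a weight that is cheap to compute and loses nothing in the exponent. This weight and its analysis are our main contribution.

The analysis uses several classical ideas. Exchanging two configurations along a path underlies the switching lemma for the Ising model \cite{GHS70,Aiz82} and disagreement percolation \cite{vdB93}. Concatenating slab-confined paths is standard for self-avoiding walks \cite{HW62}. Our lower bound on $\opt(L)$ uses the tilting argument of Shannon, Gallager and Berlekamp \cite{SGB67}. Decoding in overlapping windows appears in \cite{DKLP02,SBB23}. Local recovery under an assumed decay of correlations appears in \cite{SH25}, and local approximation of a posterior over matchings in \cite{FWY26}.

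Section \ref{sec:background} fixes notation and states the counting result that we use. Section \ref{sec:overview} states the main lemmas and derives Theorem \ref{thm:main} from them. The lemmas are proved in Sections \ref{sec:lower}, \ref{sec:sample} and \ref{sec:vote}, with routine parts in Appendices \ref{sec:matchings} and \ref{sec:slow}. Section \ref{sec:comments} discusses what our results do not cover.

\section{Background and Notations}
\label{sec:background}

Hidden constants may depend on $d$ and the rates, and all statements are for large enough $L$. We identify sets of edges or vertices with vectors over $\F_2$, so $+$ is symmetric difference. The set of odd-degree vertices of an edge set $x$ is $\partial x$. Distances are measured in the $\ell_\infty$ norm.

\subsection{The Decoding Problem}

Our graph is the nearest-neighbor graph on $(\Z/L\Z)^d$. The \textbf{error} $x$ contains each edge in direction $i$ independently with probability $p_i$, and $P$ denotes its law. We fix an integer $a$ with $(1-p_i)/p_i\le e^a$ for all $i$. Flipping one edge then changes $P(x)$ by a factor between $e^{-a}$ and $e^a$.

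When a direction $i$ is fixed, we call the coordinate $z_i$ the \textbf{height} of a vertex $z$. The other coordinates are \textbf{lateral}. Let $\phi_i(x)$ be the parity of the number of edges of $x$ that join heights $0$ and $1$. A decoder receives the \textbf{syndrome} $\partial x$, and fails unless it outputs $(\phi_1(x),\dots,\phi_d(x))$. The least possible failure probability is $\opt(L)$.

The case $d=2$ is the toric code under bit flips. The case $d=3$ is the toric code with noisy measurements and periodic time \cite{DKLP02,WHP03}. Small enough rates are subthreshold \cite{DKLP02}.

\subsection{Instances and Replicas}

An \textbf{instance} $(H,O)$ consists of a set $H$ of edges and a set $O$ of observed vertices. Its error $x\subseteq H$ is drawn from $P$ restricted to $H$, and its \textbf{observation} is $(\partial x)|_O$. We write $Q(s)$ for the probability of the observation $s$. The \textbf{posterior} is the law of $x$ given the observation.

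A \textbf{replica pair} $(x,y)$ is obtained by drawing $x$, and then drawing $y$ from the posterior. Two edge sets with a common observation $s$ occur with probability
\begin{equation}
\label{eq:replica}
P(x)P(y)/Q(s).
\end{equation}
In particular $y$ also has law $P$, and $x+y$ has even degree at every vertex of $O$.

\subsection{Counting and Sampling}

We use the following result as a black box.

\begin{theorem}[\cite{Ope26}, see also \cite{LM26}]
\label{thm:fpras}
The number of perfect matchings of a simple graph on $N$ vertices can be estimated to relative error $\epsilon$, with failure probability at most $\delta$, in worst-case time $\poly(N,1/\epsilon,\log(1/\delta))$.
\end{theorem}

Appendix \ref{sec:matchings} gives the standard reduction that puts it in the form we need.

\begin{lemma}
\label{lem:count}
Given an instance with $N$ edges and a possible observation $s$, we can
\begin{enumerate}
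\item estimate $Q(s)$ to relative error $1/4$, with failure probability at most $\delta$, and
\item sample from the posterior with total variation error at most $\delta$,
\end{enumerate}
each in time $\poly(N,\log(1/\delta))$.
\end{lemma}

For $d=2$, every graph to which we apply this lemma is planar or toroidal. In that case Theorem \ref{thm:fpras} can be replaced by Pfaffian methods \cite{Kas63,GL99}.

\subsection{Bridges}

\begin{definition}
A \textbf{bridge} $b=(U,u,v)$ is an edge set $U$ together with two distinct vertices $u,v$. Let $\delta_b=\{u,v\}$ and $Z_b(t)=\Pr[\partial(x\cap U)=t]$. The \textbf{overlap} of $b$ is
\[
\beta(b)=\sum_t\sqrt{Z_b(t)\,Z_b(t+\delta_b)}.
\]
\end{definition}

This is the Bhattacharyya coefficient between the syndrome of $U$ and the same syndrome with $u$ and $v$ flipped.

\begin{fact}
\label{fact:bridge}
Let $b=(U,u,v)$ be a bridge.
\begin{enumerate}
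\item If $U$ contains a $u$--$v$ path with $k$ edges, then $Z_b(t+\delta_b)\ge e^{-ak}Z_b(t)$ for all $t$, and $\beta(b)\ge e^{-ak/2}$.
\item If $b'=(U',u,v)$ with $U'\subseteq U$, then $\beta(b')\le\beta(b)$.
\end{enumerate}
\end{fact}

\begin{proof}
Adding the path to the error gives Part 1. For Part 2, let $Z''$ be the law of $\partial(x\cap(U\setminus U'))$, so that $Z_b(t)=\sum_wZ''(w)Z_{b'}(t+w)$. By Cauchy--Schwarz,
\[
\sqrt{Z_b(t)Z_b(t+\delta_b)}\ \ge\ \sum_wZ''(w)\sqrt{Z_{b'}(t+w)Z_{b'}(t+w+\delta_b)}.
\]
Now sum over $t$.
\end{proof}

The bridges that we care about cross a box from bottom to top.

\begin{definition}
Let $2\le\ell\le R$. An \textbf{$(i,\ell,R)$-bridge} $(U,u,v)$ is specified by the box
\[
\{z:\ u_i\le z_i\le u_i+\ell,\quad |z_j-u_j|\le R\text{ for }j\ne i\}
\]
and a vertex $v$ of this box at height $u_i+\ell$. The set $U$ consists of all edges within the box, except those lying in its bottom face or in its top face. We let $\beta_i(\ell,R)$ be the largest overlap of such a bridge.
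\end{definition}

These boxes embed in the torus when $L\ge4R$, and $\beta_i(\ell,R)$ does not depend on $L$. The endpoints of an $(i,\ell,R)$-bridge are joined in $U$ by a path with at most $dR$ edges. Taking $v$ directly above $u$ shows that $\beta_i(\ell,R)\ge e^{-a\ell/2}$.

\section{Overview of Our Algorithms}
\label{sec:overview}

We have no formula for $\opt(L)$, so we compare both it and our decoder with the overlaps $\beta_i$. A bridge can be reflected repeatedly to form a chain around the torus. No decoder can reliably tell whether a string of errors has been added along this chain. This gives the following bound, which is proved in Section \ref{sec:lower}.

\begin{lemma}
\label{lem:lower}
Let $2\le\ell\le R\le L/4$ and $m=2\lfloor L/(2\ell)\rfloor$. Then for every direction $i$,
\[
\beta_i(\ell,R)^m\ \le\ e^{O(R\sqrt m)}\,\opt(L).
\]
\end{lemma}

If we fix $\ell$ and $R$, take $m$-th roots, and let $L\to\infty$, we obtain:

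\begin{corollary}
\label{cor:decay}
If $\opt(L)\le e^{-cL}$ for infinitely many $L$, then $\beta_i(\ell,R)\le e^{-c\ell}$ for all $i$ and all $2\le\ell\le R$.
\end{corollary}

This is the only way in which we use the assumption of subthreshold noise. Our algorithms do not need to know $c$. They use the parameters
\[
h=\lceil\ln^2L\rceil,\qquad R=\lceil\ln^3L\rceil,\qquad m=2\lfloor L/(2h)\rfloor.
\]

In Section \ref{sec:sample} we show that small overlaps make the posterior local. It can then be sampled one edge at a time, looking only at distance $R+1$.

\begin{lemma}
\label{lem:sample}
\textsc{LocalSample} takes $\Ot(|H|)$ time on any instance $(H,O)$. Suppose that the noise is subthreshold, and let $\hat y$ be its output on the observation of $x$. Then $(x,\hat y)$ is within total variation distance $e^{-\Omega(R)}$ of a replica pair.
\end{lemma}

An error of $e^{-\Omega(R)}$ is much larger than $\opt(L)$, so we do not apply this lemma to the whole torus. Fix a direction $i$. The \textbf{slab} at height $k$ is the instance whose edges lie between heights $k$ and $k+h$, omitting those that lie within either of these two faces. Its observed vertices are those strictly between the faces. Every edge at an observed vertex belongs to the slab, so the observation is part of the syndrome. The $m$ slabs at heights $0,h,\dots,(m-1)h$ share no edges.

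Each slab produces a real number called its \textbf{vote}. A positive vote favors $\phi_i=0$ and a negative vote favors $\phi_i=1$. The \textbf{score} of a vote is the vote multiplied by $(-1)^{\phi_i(x)}$, so it is positive when the vote is right. Let
\[
M=L^{d-1}(2R+1)^{d-1}
\]
be the number of $(i,h,R)$-bridges that cross a slab. Our main estimate, proved in Section \ref{sec:vote}, is the following.

\begin{lemma}
\label{lem:vote}
The $m$ calls to \textsc{SlabVote} in direction $i$ take $\Ot(n)$ time in total, and their scores are independent. For subthreshold noise, each score $X$ satisfies
\[
\E\,e^{-X/2}\ \le\ 4M\,\beta_i(h,R).
\]
\end{lemma}

The last component is a slow decoder that takes the most frequent class among many posterior samples, as in \cite{TBP26}. It is analyzed in Appendix \ref{sec:slow}.

\begin{lemma}
\label{lem:slow}
For $0<\epsilon\le1$, \textsc{SlowDecode}$(\partial x,\epsilon)$ takes $\poly(n/\epsilon)$ time and fails with probability at most $(1+\epsilon)\opt(L)$.
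\end{lemma}

These pieces are combined in Algorithm \ref{alg:decode}.

\begin{algorithm}[ht]
\textsc{Decode}

\underline{Input:} Syndrome $s$, threshold $T\ge0$, accuracy $\epsilon$.

\underline{Output:} A guess for $(\phi_1,\dots,\phi_d)$.
\begin{algorithmic}[1]
\FOR{$i=1,\dots,d$}
\STATE $V_i\leftarrow\sum_{j=0}^{m-1}\textsc{SlabVote}(s,i,jh)$
\ENDFOR
\IF{$|V_i|\ge T$ for all $i$}
\RETURN $(\ind[V_1<0],\dots,\ind[V_d<0])$
\ENDIF
\RETURN $\textsc{SlowDecode}(s,\epsilon/2)$
\end{algorithmic}
\caption{Decoding by weighted votes}
\label{alg:decode}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For Part 1 we take $T=0$, so that \textsc{SlowDecode} is never called. If the noise is not subthreshold, then $\opt(L)=e^{-o(L)}$ and the bound is immediate. So assume that it is.

Let $Y_i=(-1)^{\phi_i(x)}V_i$ be the total score in direction $i$. By Lemma \ref{lem:vote} and Markov's inequality, for every real $\theta$,
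\begin{equation}
\label{eq:tail}
\Pr[Y_i\le\theta]\ \le\ e^{\theta/2}\,(4M)^m\,\beta_i(h,R)^m.
\end{equation}
Both $m\ln(4M)$ and $R\sqrt m$ are $O(L/\log L)$. Lemma \ref{lem:lower} therefore gives
\begin{equation}
\label{eq:compare}
\Pr[Y_i\le\theta]\ \le\ e^{\theta/2+O(L/\log L)}\,\opt(L).
\end{equation}
Taking $\theta=0$ and summing over $i$ proves Part 1.

For Part 2 we take $T=L/\sqrt{\ln L}$. If the votes are accepted and give a wrong answer, then $Y_i\le-T$ for some $i$. By \eqref{eq:compare}, this has probability at most
\[
d\,e^{-T/2+O(L/\log L)}\,\opt(L)\ \le\ (\epsilon/2)\,\opt(L).
\]
The probability that \textsc{SlowDecode} is called and fails is at most its failure probability when it is always called, which is at most $(1+\epsilon/2)\opt(L)$. Adding the two bounds gives the claimed accuracy.

\textsc{SlowDecode} is called only if $Y_i\le T$ for some $i$. By \eqref{eq:tail} and Corollary \ref{cor:decay}, this has probability at most $e^{-cL+o(L)}$. The call takes time $\poly(n/\epsilon)\le e^{O(L/\log L)}$, so it adds $o(1)$ to the expected running time.
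\end{proof}

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[x=0.42cm,y=0.42cm]
\begin{scope}
\draw (0,0) rectangle (8,8);
\foreach \y in {2,4,6} {\draw[dashed] (0,\y)--(8,\y);}
\draw[<->] (1,2.1)--(1,3.9);
\node[right] at (1,3) {$h$};
\node[below] at (4,0) {(a)};
\end{scope}
\begin{scope}[xshift=4.6cm]
\fill[gray!25] (1.5,2) rectangle (6.5,4);
\draw (0,0) rectangle (8,8);
\foreach \y in {2,4,6} {\draw[dashed] (0,\y)--(8,\y);}
\draw[very thick] (4,2)--(4,2.7)--(3.2,2.7)--(3.2,3.3)--(5,3.3)--(5,4);
\node[below] at (4,2) {$u$};
\node[above] at (5,4) {$v$};
\node[below] at (4,0) {(b)};
\end{scope}
\begin{scope}[xshift=9.2cm]
\fill[gray!25] (1.5,0) rectangle (6.5,8);
\draw (0,0) rectangle (8,8);
\foreach \y in {2,4,6} {\draw[dashed] (0,\y)--(8,\y);}
\draw[very thick] (4,0)--(5,2)--(4,4)--(5,6)--(4,8);
\node[below] at (4,0) {(c)};
\end{scope}
\end{tikzpicture}
\end{center}
\caption{(a) The torus cut into slabs. (b) A bridge, and a path along which the sample differs from the error. (c) Reflected copies of one bridge, closing up around the torus.}
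\label{fig:slabs}
\end{figure}

Figure \ref{fig:slabs} shows the roles of these objects for $d=2$. Each slab in (a) draws a sample $y$ and reads a guess for $\phi_i$ from it. A wrong guess means that $x+y$ crosses the slab, as in (b). The slab does not know $x$. Instead, for every box, it freezes $y$ outside the box and computes how unlikely it would be to add a string from $u$ to $v$ inside. The smallest of these log-likelihood ratios is the weight of its vote. The likeliest way for the votes to mislead us is then a hard-to-detect string in every slab. Up to a factor of $4M$ per slab, this is no more likely than the ambiguity in (c), which defeats every decoder.

\section{Bounding the Optimal Error with Bridges}
\label{sec:lower}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Let $b_1$ be an $(i,\ell,R)$-bridge of largest overlap whose lower endpoint is the origin. For $1\le k<m$, let $b_{k+1}$ be the mirror image of $b_k$ in the hyperplane at height $k\ell$. Reflections preserve $P$, so all these bridges have overlap $\beta_i(\ell,R)$. Consecutive bridges share an endpoint. Since $m$ is even, the upper endpoint of $b_m$ lies directly above the origin. If $m\ell<L$, add one more bridge, namely the straight path from this point up to height $L$. It has fewer than $2\ell$ edges, and so has overlap at least $e^{-a\ell}$.

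We now have at most $m+1$ bridges $b_k=(U_k,u_k,v_k)$ with disjoint edge sets and $\sum_k\delta_{b_k}=0$. Let $t_k=\partial(x\cap U_k)$. The tuple $t=(t_k)_k$ has law $Z(t)=\prod_kZ_{b_k}(t_k)$ and is independent of the error outside the bridges. Write $t'=(t_k+\delta_{b_k})_k$.

Tell the decoder the error outside the bridges and the unordered pair $\{t,t'\}$. This determines the syndrome, because $t$ and $t'$ have the same sum. Among the bridges, only $U_1$ has edges joining heights $0$ and $1$. The parity of $x$ on these edges is the parity of the number of vertices of $t_1$ at height $0$. Thus $t$ and $t'$ give different values of $\phi_i$, and
\[
\opt(L)\ \ge\ \frac12\sum_t\min\{Z(t),Z(t')\}
=\frac12\sum_t\sqrt{Z(t)Z(t')}\;e^{-|\Lambda(t)|/2}.
\]
Here the sums are over the support of $Z$, and
\[
\Lambda=\sum_k\Lambda_k,\qquad \Lambda_k=\ln\frac{Z_{b_k}(t_k)}{Z_{b_k}(t_k+\delta_{b_k})}.
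\]

Let $\mu$ be the probability measure proportional to $\sqrt{Z(t)Z(t')}$. It is a product measure with normalizing constant $\prod_k\beta(b_k)$. The map $t_k\mapsto t_k+\delta_{b_k}$ preserves $\mu$ and negates $\Lambda_k$. So under $\mu$ the $\Lambda_k$ are independent with mean zero. Fact \ref{fact:bridge} gives $|\Lambda_k|\le adR$, and hence $\E_\mu|\Lambda|\le adR\sqrt{m+1}$. By Jensen's inequality,
\[
\opt(L)\ \ge\ \tfrac12\,\beta_i(\ell,R)^m\,\exp\Bigl(-a\ell-\tfrac12adR\sqrt{m+1}\Bigr).\qedhere
\]
\end{proof}

Taking $\ell=R=2$ also shows that $\opt(L)\ge e^{-O(L)}$.

\section{Sampling Errors Locally}
\label{sec:sample}

We first relate overlaps to the difference between two replicas. Part 1 of the next lemma loses nothing in the exponent, and is used for the votes. Part 2 loses a square root but applies to any instance.

\begin{lemma}
\label{lem:switch}
Let $(x,y)$ be a replica pair of an instance $(H,O)$, and let $b=(U,u,v)$ be a bridge with $U\subseteq H$. Let $A_b$ be the event that $(x+y)\cap U$ contains a $u$--$v$ path.
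\begin{enumerate}
\item If $u,v\notin O$, then for every $t$,
\[
\Pr[A_b\text{ and }\partial(y\cap U)=t]\ \le\ \min\{Z_b(t),Z_b(t+\delta_b)\}.
\]
\item In all cases, $\Pr[A_b]\le\sqrt{2\beta(b)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs in $A_b$ that have a common observation $s$, and put $s'=s+\delta_b|_O$. Choose a $u$--$v$ path $\gamma\subseteq(x+y)\cap U$ by a rule that depends only on $x+y$. The map
\[
(x,y)\mapsto(x+\gamma,\ y+\gamma)
\]
is an involution on these pairs. It exchanges $s$ with $s'$ and adds $\delta_b$ to $\partial(y\cap U)$. It preserves $P(x)P(y)$, because each edge of $\gamma$ lies in exactly one of $x$ and $y$. It therefore preserves the measure
\[
\nu(x,y)=\frac{P(x)P(y)}{\max\{Q(s),Q(s')\}}
\]
on these pairs. By \eqref{eq:replica}, $\nu$ is dominated by the law of the replica pair, under which $\partial(y\cap U)$ has law $Z_b$. Hence
\[
\nu\bigl(\partial(y\cap U)=t\bigr)=\nu\bigl(\partial(y\cap U)=t+\delta_b\bigr)\le\min\{Z_b(t),Z_b(t+\delta_b)\}.
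\]
If $u,v\notin O$ then $s'=s$, and $\nu$ equals the replica law on $A_b$. This proves Part 1.

In general, summing over $t$ gives $\nu(A_b)\le\beta(b)$. Let $\rho=\max\{1,Q(s')/Q(s)\}$. Then $\nu(A_b)=\E[\ind_{A_b}/\rho]$ and $\E\rho\le1+\sum_sQ(s')\le2$. By Cauchy--Schwarz, $\Pr[A_b]^2\le\nu(A_b)\,\E\rho\le2\beta(b)$.
\end{proof}

\begin{lemma}
\label{lem:long}
Suppose that the noise is subthreshold. Let $(x,y)$ be a replica pair of any instance $(H,O)$, and let $z$ be a vertex. The probability that $x+y$ contains a path from $z$ to a vertex at distance at least $R$ is at most
\[
\eta:=\sqrt2\,d\,(2R+1)^{2d-1}e^{-cR/2}.
\]
\end{lemma}

\begin{proof}
Follow the path from $z$, lifted to $\Z^d$, until the range of some coordinate $i$ first has length $R$. At that time every coordinate has range of length at most $R$. Take a minimal subpath joining the lowest height to the highest. Its inner vertices lie strictly between these heights. So it lies in an $(i,R,R)$-bridge $(U,u,v)$ and joins $u$ to $v$, where $u$ is within distance $R$ of $z$.

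There are at most $d(2R+1)^{2d-1}$ such bridges. For each of them, apply Part 2 of Lemma \ref{lem:switch} to $(U\cap H,u,v)$. Its overlap is at most $e^{-cR}$ by Fact \ref{fact:bridge} and Corollary \ref{cor:decay}.
\end{proof}

The sampler is given in Algorithm \ref{alg:sample}. It fixes the edges one at a time, each according to the posterior of a window around it.

\begin{algorithm}[ht]
\textsc{LocalSample}

\underline{Input:} Instance $(H,O)$ and observation $s$.

\underline{Output:} An edge set with observation $s$, or \textbf{fail}.
\begin{algorithmic}[1]
\STATE $\hat y\leftarrow\emptyset$
\FOR{each edge $e$ of $H$, in a fixed order}
\STATE Let $z$ be an endpoint of $e$, and let $O'$ be the vertices of $O$ within distance $R$ of $z$.
\STATE Let $W$ be the remaining edges of $H$ with both ends within distance $R+1$ of $z$.
\STATE If $s|_{O'}$ is not a possible observation of $(W,O')$, return \textbf{fail}.
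\STATE Sample $w$ from the posterior of $(W,O')$ given $s|_{O'}$, with error $e^{-R}$.
\STATE If $e\in w$, set $\hat y\leftarrow\hat y+e$ and $s\leftarrow s+(\partial e)|_O$.
\STATE Remove $e$ from $H$.
\ENDFOR
\RETURN $\hat y$ if $s=0$, and \textbf{fail} otherwise
\end{algorithmic}
\caption{Sampling from the posterior using small windows}
\label{alg:sample}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:sample}]
Each window has $O(R^d)$ edges. Line 5 is a linear system over $\F_2$, and Line 6 takes $\poly(R)$ time by Lemma \ref{lem:count}. This gives the running time.

We compare the algorithm with an exact sampler, which fixes the edges in the same order using all of $O$ in place of $O'$. The exact sampler produces a posterior sample $y$, and $y$ has law $P$. Consider its step at an edge $e$, and let $H'$ be the set of remaining edges. The current vector $s$ equals $(\partial(y\cap H'))|_O$, so it is distributed as the observation of $(H',O)$. Let $\pi(s)$ be the probability that the exact sampler includes $e$. Let $\hat\pi(s)$ be the posterior probability of $e$ in the window. We claim that
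\begin{equation}
\label{eq:marginal}
\E\,|\pi(s)-\hat\pi(s)|\le\eta.
\end{equation}

To see this, let $(w,w')$ be a replica pair of $(H',O')$, and put $s=(\partial w)|_O$. Then $\E[w_e\mid s]=\pi(s)$. Every edge of $H'$ that meets $O'$ is in $W$, so $\E[w'_e\mid w]=\hat\pi(s)$. If $f(s)$ is the sign of $\pi(s)-\hat\pi(s)$, it follows that
\[
\E\,|\pi(s)-\hat\pi(s)|=\E\,[f(s)(w_e-w'_e)].
\]
Only pairs with $e\in w+w'$ contribute. Let $C$ be the connected component of $w+w'$ that contains $e$, and suppose that all its vertices are within distance $R$ of $z$. Then every vertex of $O$ on $C$ belongs to $O'$, and so has even degree in $C$. Adding $C$ to both $w$ and $w'$ therefore preserves $s$, the component $C$, and the probability \eqref{eq:replica}. It also negates $w_e-w'_e$. So these pairs contribute zero in total. The remaining pairs have probability at most $\eta$ by Lemma \ref{lem:long}, which proves \eqref{eq:marginal}.

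Run both samplers on the observation of $x$, and couple their choices optimally for as long as they agree. Until they disagree, \textsc{LocalSample} cannot fail. The probability that the first disagreement occurs at a given edge is at most $\eta+e^{-R}$. So $\hat y=y$ except with probability $|H|(\eta+e^{-R})=e^{-\Omega(R)}$.
\end{proof}

\section{Converting Samples to Votes}
\label{sec:vote}

Fix a direction $i$ and the slab at height $k$. For an edge set $y$, let $\psi(y)$ be the parity of the number of its edges that join heights $k$ and $k+1$. Summing the degrees of $x$ over heights $1,\dots,k$ gives
\begin{equation}
\label{eq:flux}
\phi_i(x)=\psi(x)+\sum_{z:\,1\le z_i\le k}(\partial x)(z)\pmod2.
\end{equation}
Guessing $\phi_i(x)$ is thus the same as guessing $\psi(x)$.

Let $\mathcal B$ be the set of the $M$ $(i,h,R)$-bridges whose lower endpoint has height $k$. Their edges lie in the slab, and their endpoints are unobserved. For $b=(U,u,v)\in\mathcal B$ and $t=\partial(y\cap U)$, define
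\[
g_b(y)=\ln\frac{Z_b(t)}{Z_b(t+\delta_b)},\qquad\text{and let}\qquad
g(y)=\max\Bigl\{0,\ \min_{b\in\mathcal B}g_b(y)\Bigr\}.
\]
Applying Fact \ref{fact:bridge} to a bridge with $v$ directly above $u$ shows that $g(y)\le ah$. Algorithm \ref{alg:vote} uses an estimate of $g$ as the weight of its vote.

\begin{algorithm}[ht]
\textsc{SlabVote}

\underline{Input:} Syndrome $s$, direction $i$, height $k$.

\underline{Output:} A vote in $[-ah,ah]$.
\begin{algorithmic}[1]
\STATE Run \textsc{LocalSample} on the slab at height $k$ to get $\hat y$. If it fails, return $0$.
\STATE For each $b\in\mathcal B$, estimate $g_b(\hat y)$ to within $\pm1$, with failure probability $2e^{-R}$.
\STATE Let $\hat g$ be the smallest of these estimates, truncated to $[0,ah]$.
\STATE $\hat\phi\leftarrow\psi(\hat y)+\sum_{z:\,1\le z_i\le k}s(z)$
\RETURN $(-1)^{\hat\phi}\,\hat g$
\end{algorithmic}
\caption{The vote of one slab}
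\label{alg:vote}
\end{algorithm}

We first analyze the vote for an exact sample and an exact weight.

\begin{lemma}
\label{lem:ideal}
Suppose that the noise is subthreshold. Let $(x,y)$ be a replica pair of the slab, and let $X^*=(-1)^{\psi(x+y)}g(y)$. Then
\[
\E\,e^{-X^*/2}\ \le\ 2M\beta_i(h,R)+L^{d-1}\eta\,e^{ah/2}.
\]
\end{lemma}

\begin{proof}
Write $\beta=\beta_i(h,R)$. We have
\[
\E\,e^{-X^*/2}\ \le\ \E\,e^{-g(y)/2}+\E\bigl[\ind[\psi(x+y)=1]\,e^{g(y)/2}\bigr].
\]
The first term accounts for correct votes of low weight. Since $y$ has law $P$,
\[
\E\,e^{-g(y)/2}\ \le\ \sum_{b\in\mathcal B}\E\,e^{-g_b(y)/2}
=\sum_{b\in\mathcal B}\sum_tZ_b(t)\sqrt{\frac{Z_b(t+\delta_b)}{Z_b(t)}}\ \le\ M\beta.
\]

The second term accounts for wrong votes. Suppose that $\psi(x+y)=1$. Then some component of $x+y$ has odd total degree on the bottom face. All observed vertices have even degree, so this component also meets the top face. Hence $x+y$ contains a path from a bottom vertex $u$ to a top vertex $v$.

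Either this path reaches distance $R$ from $u$, or it lies in a bridge $b\in\mathcal B$ and the event $A_b$ of Lemma \ref{lem:switch} occurs. By Lemma \ref{lem:long}, the first case has probability at most $L^{d-1}\eta$, and so contributes at most $L^{d-1}\eta\,e^{ah/2}$. For the second case we use $g\le\max\{0,g_b\}$ and Part 1 of Lemma \ref{lem:switch}:
\begin{align*}
\E\bigl[\ind_{A_b}\,e^{g(y)/2}\bigr]
&\le\sum_t\min\{Z_b(t),Z_b(t+\delta_b)\}\cdot\max\Bigl\{1,\sqrt{Z_b(t)/Z_b(t+\delta_b)}\Bigr\}\\
&\le\sum_t\sqrt{Z_b(t)Z_b(t+\delta_b)}\ \le\ \beta.
\end{align*}
The sums are over the support of $Z_b$. Each summand in the first line equals $\sqrt{Z_b(t)Z_b(t+\delta_b)}$ if $Z_b(t)\ge Z_b(t+\delta_b)$, and equals $Z_b(t)$ otherwise. Summing over $b\in\mathcal B$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vote}]
Line 1 takes $\Ot(L^{d-1})$ time by Lemma \ref{lem:sample}. For Line 2, note that $Z_b$ is the law of the observation of the instance $U$ with all vertices observed. So two calls to Lemma \ref{lem:count} give $g_b(\hat y)$ to within $\pm1$ in $\poly(R)$ time. The sums in Line 4 are prefix sums, computed once per direction. The $m$ slabs therefore take $\Ot(n)$ time in total.

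By \eqref{eq:flux}, the score is $X=(-1)^{\psi(x+\hat y)}\hat g$, or $0$ if the sampler fails. It depends only on the error inside the slab and on the coins used for that slab. The slabs share no edges, so their scores are independent.

By Lemma \ref{lem:sample}, we can couple the algorithm with a replica pair $(x,y)$ so that $\hat y=y$ and $|\hat g-g(y)|\le1$, except with probability $e^{-\Omega(R)}+2Me^{-R}=e^{-\Omega(R)}$. Outside this exceptional event $X\ge X^*-1$, and in all cases $X\ge-ah$. Lemma \ref{lem:ideal} then gives
\[
\E\,e^{-X/2}\ \le\ 2\sqrt e\,M\beta_i(h,R)+e^{ah/2-\Omega(R)}.
\]
Since $R/h\to\infty$, the last term is at most $\frac12e^{-ah/2}\le\frac12\beta_i(h,R)$. The total is at most $4M\beta_i(h,R)$.
\end{proof}

\section{Comments / Future Work}
\label{sec:comments}

Figure \ref{fig:costs} lists the components of our decoder. Apart from the slow path, every call to the counting and sampling routines is on a graph of polylogarithmic size. This is why their large polynomial running times affect only the power of $\log n$. That power is correspondingly large, and we make no claim about practical code sizes.

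\begin{figure}[ht]
\begin{center}
\begin{tabular}{l|c|c|c}
Step & Instance size & Expected calls & Expected time\\
\hline
Sampling a window & $O(R^d)$ & $O(n)$ & $\Ot(n)$\\
Weighing a bridge & $O(hR^{d-1})$ & $dmM$ & $\Ot(n)$\\
Adding the votes & $m$ & $d$ & $\Ot(L)$\\
\textsc{SlowDecode} & $n$ & $e^{-\Omega(L)}$ & $o(1)$
\end{tabular}
\end{center}
\caption{Costs of the steps of \textsc{Decode} for subthreshold noise.}
\label{fig:costs}
\end{figure}

Part 2 of Theorem \ref{thm:main} assumes that the optimal decoder suppresses errors exponentially. It says nothing at the threshold itself, or at any rates where $\opt(L)$ tends to zero more slowly. It also bounds the time only on average. A worst-case bound would require a fast way to resolve syndromes for which two classes are nearly tied.

Two properties of the noise are essential to our proofs. Lemma \ref{lem:lower} uses reflection symmetry to close a chain of bridges. Decoding graphs for circuit-level noise have diagonal edges and can lack this symmetry. The cheapest string across a slab may then be tilted, and cheaper per unit height than any closed string. Lemma \ref{lem:switch} uses the fact that each fault flips at most two observed vertices. This fails when $X$ and $Z$ errors are decoded jointly under depolarizing noise. Extending Theorem \ref{thm:main} to either setting would be interesting.

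\begin{thebibliography}{DKLP02}
\small

\bibitem[Agi26]{Agi26} N. Agia. Cluster decoders part I: Near-optimality on the surface code. arXiv:2612.06400, 2026.

\bibitem[Aiz82]{Aiz82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.

\bibitem[Baz26]{Baz26} L. Bazzi. Improved decoding algorithms for surface codes under independent bit-flip and phase-flip errors. arXiv:2601.00972, 2026.

\bibitem[BH13]{BH13} S. Bravyi and J. Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} 111, 2013.

\bibitem[BSV14]{BSV14} S. Bravyi, M. Suchara, and A. Vargo. Efficient algorithms for maximum likelihood decoding in the surface code. \emph{Phys. Rev. A} 90, 2014.

\bibitem[BV13]{BV13} S. Bravyi and A. Vargo. Simulation of rare events in quantum error correction. \emph{Phys. Rev. A} 88, 2013.

\bibitem[CW26]{CW26} R. Curticapean and J. Wang. Planar perfect matching counting is as hard as determinants. arXiv:2606.03975, 2026.

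\bibitem[Del20]{Del20} N. Delfosse. Hierarchical decoding to reduce hardware requirements for quantum computing. arXiv:2001.11427, 2020.

\bibitem[DKLP02]{DKLP02} E. Dennis, A. Kitaev, A. Landahl, and J. Preskill. Topological quantum memory. \emph{J. Math. Phys.} 43, 2002.

\bibitem[DN21]{DN21} N. Delfosse and N. Nickerson. Almost-linear time decoding algorithm for topological codes. \emph{Quantum} 5, 2021.

\bibitem[DZ20]{DZ20} N. Delfosse and G. Z\'emor. Linear-time maximum likelihood decoding of surface codes over the quantum erasure channel. \emph{Phys. Rev. Research} 2, 2020.

\bibitem[Fis66]{Fis66} M. E. Fisher. On the dimer solution of planar Ising models. \emph{J. Math. Phys.} 7, 1966.

\bibitem[For68]{For68} G. D. Forney. Exponential error bounds for erasure, list, and decision feedback schemes. \emph{IEEE Trans. Inform. Theory} 14, 1968.

\bibitem[FWY26]{FWY26} Z. Fan, T. L. H. Wee, and K. Y. Yang. Bayesian inference of planted matchings: Local posterior approximation and infinite-volume limit. arXiv:2603.08542, 2026.

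\bibitem[GHS70]{GHS70} R. Griffiths, C. Hurst, and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11, 1970.

\bibitem[GL99]{GL99} A. Galluccio and M. Loebl. On the theory of Pfaffian orientations I. \emph{Electron. J. Combin.} 6, 1999.

\bibitem[GNBJ23]{GNBJ23} C. Gidney, M. Newman, P. Brooks, and C. Jones. Yoked surface codes. arXiv:2312.04522, 2023.

\bibitem[HW62]{HW62} J. M. Hammersley and D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math.} 13, 1962.

\bibitem[JVV86]{JVV86} M. Jerrum, L. Valiant, and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.

\bibitem[Kas63]{Kas63} P. W. Kasteleyn. Dimer statistics and phase transitions. \emph{J. Math. Phys.} 4, 1963.

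\bibitem[Kit03]{Kit03} A. Kitaev. Fault-tolerant quantum computation by anyons. \emph{Ann. Physics} 303, 2003.

\bibitem[LM26]{LM26} C. Liu and B. Meng. A simplified proof of the FPRAS for counting perfect matchings. arXiv:2610.26803, 2026.

\bibitem[Ope26]{Ope26} OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, github.com/openai/math, September 2026.

\bibitem[SBB+23]{SBB23} L. Skoric, D. Browne, K. Barnes, N. Gillespie, and E. Campbell. Parallel window decoding enables scalable fault tolerant quantum computation. \emph{Nature Commun.} 14, 2023.

\bibitem[SGB67]{SGB67} C. Shannon, R. Gallager, and E. Berlekamp. Lower bounds to error probability for coding on discrete memoryless channels I. \emph{Inform. and Control} 10, 1967.

\bibitem[SH25]{SH25} S. Sang and T. Hsieh. Stability of mixed-state quantum phases via finite Markov length. \emph{Phys. Rev. Lett.} 134, 2025.

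\bibitem[SNV24]{SNV24} N. Shutty, M. Newman, and B. Villalonga. Efficient near-optimal decoding of the surface code through ensembling. arXiv:2401.12434, 2024.

\bibitem[T+25]{Tos25} R. Toshio et al. Decoder switching: Breaking the speed-accuracy tradeoff in real-time quantum error correction. Preprint, 2025.

\bibitem[TBP26]{TBP26} Z. Tobias, N. P. Breuckmann, and B. Placke. Optimal decoding with the worm. arXiv:2603.05428, 2026.

\bibitem[vdB93]{vdB93} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152, 1993.

\bibitem[WHP03]{WHP03} C. Wang, J. Harrington, and J. Preskill. Confinement-Higgs transition in a disordered gauge theory and the accuracy threshold for quantum memory. \emph{Ann. Physics} 303, 2003.

\end{thebibliography}

\appendix

\section{Reduction to Perfect Matchings}
\label{sec:matchings}

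We use Fisher's gadgets \cite{Fis66}, which were also applied to decoding in \cite{Baz26}.

\begin{proof}[Proof of Lemma \ref{lem:count}]
Up to a known factor, $Q(s)$ is the total weight of the edge sets with the prescribed degree parities on $O$. An edge in direction $i$ has weight $p_i/(1-p_i)$, which is a ratio of two fixed integers. We transform this sum in four steps.

\begin{enumerate}
\item Merge all unobserved vertices into one vertex, and prescribe for it the parity $\sum_{z\in O}s(z)$. This adds no constraint. Loops are unconstrained, so we remove them and sample them separately. We also remove isolated vertices.

\item Split each vertex of degree more than three into a path of degree-three vertices, joined by new edges of weight $1$. One of these vertices keeps the prescribed parity and the others are even. Each solution extends uniquely to the new edges.

\item Replace each vertex by a triangle, attaching its edges to distinct corners. A matching has one completion inside the triangle if an odd number of corners are covered from outside, and none otherwise. For an even vertex, insert a new vertex between one corner and its edge. That corner is then covered from outside exactly when the edge is unused, which reverses the parity.

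\item Replace each edge $zz'$ of weight $q/r$ by a path $z,w,w',z'$, with $q$ parallel copies of $zw$ and $r$ parallel copies of $ww'$. This gadget covers both $z$ and $z'$ in $q$ ways, and neither in $r$ ways. Finally, subdivide every edge twice to make the graph simple.
\end{enumerate}

The resulting graph has size $O(N)$. Each solution corresponds to a number of perfect matchings proportional to its weight, with a known constant. Part 1 now follows from Theorem \ref{thm:fpras}.

Perfect matchings are self-reducible. For such problems, Jerrum, Valiant and Vazirani \cite{JVV86} convert a fully polynomial randomized approximation scheme into a sampler with error $\delta$ and running time polynomial in the input size and $\log(1/\delta)$. A uniform perfect matching yields a posterior sample, which gives Part 2.
\end{proof}

\section{The Slow Decoder}
\label{sec:slow}

\textsc{SlowDecode} draws $K=O(\epsilon^{-2}\log(2/\epsilon))$ independent samples from the posterior on the whole torus. It returns the most frequent value of $(\phi_1,\dots,\phi_d)$ among them.

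\begin{proof}[Proof of Lemma \ref{lem:slow}]
Suppose first that the samples are exact. Fix the syndrome, and let $1-q$ be the posterior probability of a most likely class. The average of $q$ over syndromes is $\opt(L)$. We show that the conditional failure probability is at most $(1+\epsilon/2)q$.

If $q\le1/16$, the decoder returns another class only when at least half of the samples miss the most likely one. This has probability at most
\[
2^Kq^{K/2}=(4q)^{K/2}\le16q\,2^{-K}\le\epsilon q/2.
\]
If $q>1/16$, we use Hoeffding's inequality. Except with probability $\epsilon/64$, all $2^d$ frequencies are within $\epsilon/128$ of their means. The posterior probability of the returned class is then within $\epsilon/64$ of the maximum. So the failure probability is at most $q+\epsilon/32\le(1+\epsilon/2)q$.

We draw each sample by Lemma \ref{lem:count} with error $\epsilon e^{-L^2}/(2K)$, which takes $\poly(n/\epsilon)$ time. Since $\opt(L)\ge e^{-O(L)}$, the inexact samples add at most $(\epsilon/2)\opt(L)$ to the failure probability.
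\end{proof}

\section{Planar Codes}
\label{sec:planar}

A \textbf{patch} has vertex set $\{0,\dots,L\}\times\prod_{j\ge2}\{1,\dots,L_j\}$, where $L\le L_j\le L^{O(1)}$. The faces $z_1=0$ and $z_1=L$ are unobserved, and the edges within them are omitted. The decoder must output $\phi_1(x)$. For $d=2$ this is the planar code. For $d=3$ it is a memory experiment with $L_3$ rounds, the last of which is measured perfectly.

\begin{theorem}
Theorem \ref{thm:main} holds for any family of patches, with $n$ and $\opt$ referring to the patch, in each of the following cases.
\begin{enumerate}
\item All rates $p_i$ are equal, and the term subthreshold refers to the patches.
\item The rates are arbitrary and are subthreshold for the torus.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:lower} holds for the patch with $i=1$. We place the chain of bridges along the central axis, where there is room for it because $L_j\ge4R$. Now $\sum_k\delta_{b_k}$ consists of two unobserved vertices, so $t$ and $t'$ still give the same observation. The rest of that proof is unchanged.

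The conclusion of Corollary \ref{cor:decay} holds in all directions. In the second case this is the corollary itself. In the first case, for subthreshold noise, it holds for $i=1$ by the previous paragraph, and $\beta_i=\beta_1$ by symmetry. Section \ref{sec:sample} and Appendix \ref{sec:slow} then apply as written.

We run \textsc{Decode} in direction $1$ only, intersecting all slabs and bridges with the patch and keeping the bridges with both endpoints in it. A truncated bridge is still connected, and has overlap at most $\beta_1(h,R)$ by Fact \ref{fact:bridge}. The bridges with $v$ directly above $u$ keep their straight paths, so $g\le ah$ still holds. In Section \ref{sec:vote}, the factor $L^{d-1}$ is replaced by $\prod_{j\ge2}L_j$, both in $M$ and in Lemma \ref{lem:ideal}. This number is $O(n/L)$ and is polynomial in $L$. Hence the running time remains $\Ot(n)$, and \eqref{eq:tail} and \eqref{eq:compare} hold as before.
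\end{proof}

\end{document}
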